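\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,tikz-cd}
\usepackage[hmargin=3.4cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\HM}{\mathcal{HM}}
\newcommand{\HT}{\mathcal{HT}}
\newcommand{\CV}{\mathcal{CV}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\Ab}{\mathbb A}
\newcommand{\cusp}{\mathsf S}
\newcommand{\trop}{\mathrm{trop}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\HMod}{\mathrm{HMod}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
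\newcommand{\Gr}{\mathrm{Gr}}

\title[Handlebodies and low weight cohomology]{Handlebodies and the low weight cohomology of local systems on moduli spaces of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the handlebody group computes a whole range of weights in the compactly supported cohomology of $\M_g$ with symplectic coefficients. For the local system of highest weight $\lambda$, it accounts for exactly the Tate classes of weight less than $2\lambda_g$. The other classes in this range come from elliptic cusp forms, and we compute the first of them. In weight zero we prove two conjectures of Hainaut and Petersen, which express the answer in terms of $\Out(F_g)$. In particular, Kontsevich's odd graph complex computes the top weight cohomology of a local system on $\M_g$.
\end{abstract}

\maketitle

\section{Introduction}

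\subsection{Local systems on the moduli space of curves}

Throughout, $g\geq 2$ and all cohomology is rational. Let $\Mod_g$ be the mapping class group of a closed surface $\Sigma_g$, and let $\M_g$ be the moduli stack of smooth curves. Let $\HH$ be the variation of Hodge structure on $\M_g$ given by the first cohomology of the curve. A partition $\lambda=(\lambda_1\geq\dots\geq\lambda_g\geq 0)$ determines an irreducible representation of $\mathrm{Sp}_{2g}$, and hence a variation $\VV_\lambda\subset\HH^{\otimes|\lambda|}$ of weight $|\lambda|$.

The mixed Hodge structures $H_c^\bullet(\M_g,\VV_\lambda)$ are the building blocks of the cohomology of all the spaces $\M_{g,n}$. In genus two they can be studied by automorphic methods \cite{petersen}, but these methods are not available for general $g$.

For the moduli space $\mathcal A_g$ of abelian varieties there is a guiding principle. Classes of low weight come from the boundary, and they are governed by parabolic subgroups; see \cite{harder}. Our aim is to establish this principle for $\M_g$, following the dictionary below.

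\begin{table}[h]
\begin{tabular}{l|l|l}
 & $\mathcal A_g$ & $\M_g$\\ \hline
fundamental group & $\mathrm{Sp}_{2g}(\Z)$ & $\Mod_g$\\
stabilizer of the deepest cusp & Siegel parabolic & $\HMod_g$\\
its discrete Levi quotient & $\mathrm{GL}_g(\Z)$ & $\Out(F_g)$\\
tropical space & positive definite forms modulo $\mathrm{GL}_g(\Z)$ & $\CV_g$
\end{tabular}
\end{table}

The entries of the last column are as follows.
\begin{enumerate}
\item Fix a handlebody with boundary $\Sigma_g$. The \emph{handlebody group} $\HMod_g\subset\Mod_g$ consists of the mapping classes that extend over it. A \emph{meridian} is an essential simple closed curve bounding a disk in the handlebody.
\item The action on the fundamental group of the handlebody is a surjection $\HMod_g\to\Out(F_g)$. Its kernel is generated by Dehn twists about meridians \cite{luft}. We put $V=H^1(F_g,\Q)$ and $V_\lambda=S^\lambda V$, where $S^\lambda$ is the Schur functor.
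\item The space $\CV_g$ is the quotient stack of unnormalized Outer space by $\Out(F_g)$. It parametrizes connected metric graphs with first Betti number $g$ and all valences at least three.
\end{enumerate}

Hainaut and Petersen \cite{hp} found the corresponding neighborhood of the cusp. Fix $\varepsilon<2\operatorname{arcsinh}1$, and call a closed geodesic \emph{short} if its length is less than $\varepsilon$. Let $\HM_g\subset\M_g$ be the open locus of hyperbolic surfaces whose short geodesics cut them into planar pieces. They prove that $\HM_g$ is a classifying space for $\HMod_g$. The dual graph of the short geodesics defines a proper map $\tau:\HM_g\to\CV_g$.

\subsection{Top weight cohomology}

Chan--Galatius--Payne \cite{cgp1,cgp2} identified $W_0H_c^\bullet(\M_{g,n})$ with $H_c^\bullet(\CV_{g,n})$, where $\CV_{g,n}$ is the space of graphs with $n$ legs. Hainaut and Petersen observed that this identification factors through the handlebody locus. They conjectured a version with coefficients \cite[Conjecture 5.3]{hp}, which was known for $g=2$.

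We prove it for a larger class of coefficients. Call an admissible variation of mixed Hodge structure on $\M_g$ \emph{symplectic} if its weight graded pieces are sums of variations $\VV_\lambda(-n)$ with $n\geq0$. Symplectic variations form an abelian category.

\begin{thm}\label{thm:zero}
There is an exact functor $\VV\mapsto\VV^\trop$ from symplectic variations to representations of $\Out(F_g)$, together with a natural inclusion $\tau^\ast\VV^\trop\subset\VV|_{\HM_g}$, such that the composite
$$H_c^\bullet(\CV_g,\VV^\trop)\longrightarrow H_c^\bullet(\HM_g,\VV)\longrightarrow H_c^\bullet(\M_g,\VV)$$
is an isomorphism onto $W_0H_c^\bullet(\M_g,\VV)$. One has $\VV_\lambda^\trop=V_\lambda$, so that
$$H_c^\bullet(\CV_g,V_\lambda)\cong W_0H_c^\bullet(\M_g,\VV_\lambda).$$
\end{thm}

Their other conjecture \cite[Conjecture 5.1]{hp} concerns the forgetful maps $\pi:\M_{g,n}\to\M_g$ and $\rho:\CV_{g,n}\to\CV_g$. The Leray--Serre spectral sequence of $\rho$ was studied by Bibby--Chan--Gadish--Yun \cite{bcgy}.

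\begin{thm}\label{thm:leray}
For all $n$ and $q$ one has $(R^q\pi_!\Q)^\trop\cong R^q\rho_!\Q$. There is an isomorphism of spectral sequences
\[\begin{tikzcd}
H^p_c(\CV_g,R^q\rho_!\Q)\arrow[r,Rightarrow]\arrow[d,"\cong"]&H_c^{p+q}(\CV_{g,n})\arrow[d,"\cong"]\\
W_0H^p_c(\M_g,R^q\pi_!\Q)\arrow[r,Rightarrow]&W_0H_c^{p+q}(\M_{g,n}).
\end{tikzcd}\]
On $E_2$ it is the map proposed in \cite[\S5]{hp}, and on abutments it is the isomorphism of Chan--Galatius--Payne.
\end{thm}

The commutative graph complex of Kontsevich \cite{kontsevich} has an even and an odd version. The even one computes $W_0H^\bullet_c(\M_g)$. Theorem \ref{thm:zero} places the odd one in the same setting.

\begin{cor}\label{cor:odd}
Let $(k^g)=(k,\dots,k)$. Then $W_0H_c^j(\M_g,\VV_{(k^g)})$ is the cohomology of the commutative graph complex in loop order $g$, at the graphs with $j$ edges. The complex is the even one if $k$ is even, and the odd one if $k$ is odd.
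\end{cor}

For odd $k$ and $j=3g-3$ we obtain the space $\mathcal J_g$ of connected trivalent Jacobi diagrams of loop order $g$, modulo the AS and IHX relations.

\subsection{Beyond the top weight}

Outer space sees only weight zero. Our main theorem is that the handlebody group sees much more.

\begin{thm}\label{thm:main}
The groups $H_c^\bullet(\HM_g,\VV_\lambda)$ carry natural mixed Hodge structures of Tate type, and the map
$$H_c^\bullet(\HM_g,\VV_\lambda)\longrightarrow H_c^\bullet(\M_g,\VV_\lambda)$$
is a morphism of mixed Hodge structures. It is an isomorphism on $\Gr^W_w$ for $w=0$ and for every even $w<2\lambda_g$.
\end{thm}

Under Poincar\'e duality this is the map $H_\bullet(\HMod_g,\VV_\lambda)\to H_\bullet(\Mod_g,\VV_\lambda)$ in group homology. One consequence is a periodicity in the highest weight.

\begin{cor}\label{cor:period}
For every even $w<2\lambda_g$ there is a natural isomorphism
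$$\Gr^W_wH_c^\bullet(\M_g,\VV_\lambda)\cong\Gr^W_wH_c^\bullet(\M_g,\VV_{\lambda+(2^g)}).$$
\end{cor}

We can also say what the handlebody group misses. Let $\cusp_a$ be the Hodge structure of weight $a-1$ attached to the cusp forms of weight $a$ for $\mathrm{SL}_2(\Z)$. Put $k=\lambda_g$ and $\mu=(\lambda_1,\dots,\lambda_{g-1})$.

\begin{thm}\label{thm:cusp}
Let $w<2k$ be odd. Then $\Gr^W_wH_c^\bullet(\M_g,\VV_\lambda)$ is a direct summand of a sum of Tate twists of the $\cusp_a$, and it vanishes if $w\leq k+1$. If $k\geq3$ is odd, then
$$\Gr^W_{k+2}H_c^j(\M_g,\VV_\lambda)\cong\big(\cusp_{k+3}\oplus\cusp_{k+1}(-1)\big)\otimes B^{j-2}.$$
Here $B^\bullet$ is the graph cohomology defined in Subsection \ref{subsec:first}. For $g\geq3$ it sits in a long exact sequence
$$\cdots\to H_c^p(\CV_{g-1},V^\vee\otimes V_\mu)\to B^p\to H_c^{p-1}(\CV_{g-1},V_\mu)\to H_c^{p+1}(\CV_{g-1},V^\vee\otimes V_\mu)\to\cdots$$
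in which $V$ and $V_\mu$ are formed from $F_{g-1}$.
\end{thm}

\begin{cor}\label{cor:sharp}
For $g\geq3$ and odd $k\geq3$,
$$\Gr^W_{k+2}H_c^{3g-3}(\M_g,\VV_{(k^g)})\cong\big(\cusp_{k+3}\oplus\cusp_{k+1}(-1)\big)\otimes\mathcal J_{g-1}.$$
This is nonzero for $k\geq9$. Thus the vanishing range in Theorem \ref{thm:cusp} is optimal in every genus $g\geq3$.
\end{cor}

\begin{rem}
Several ingredients have precedents. The principle that weight zero is computed by a tropical or non-archimedean space goes back to Deligne and Berkovich \cite{berkovich}. Kalugin \cite{kalugin} treats weights on $\M_{g,n}$ by means of sheaves on tropical moduli spaces. Hain \cite{hain} discovered the relation between relative weight filtrations and handlebody groups that underlies our functor $\VV^\trop$; it is also used by Dupont--Hain \cite{dh}. Our Lemma \ref{lem:tails} adapts to twisted coefficients the way in which \cite{cgp1,cgp2} discard vertices of positive genus. Graph complexes with a cusp form at a special vertex were introduced by Payne--Willwacher \cite{pw11}.
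\end{rem}

\begin{rem}
We make no claim about positive weights $w\geq2\lambda_g$. In particular, Theorem \ref{thm:main} covers only weight zero when the coefficients are constant. In that case weight two has been computed for $\M_g$ in \cite{pw2} and for the handlebody group in \cite{bbw}.
\end{rem}

\section{Some Hodge theory at the boundary}

We use Saito's mixed Hodge modules \cite{saito}; for stacks see \cite{tubach}. The following estimate \cite[\S4.5]{saito} will be used constantly. If $T$ is smooth and $\LL$ is an admissible variation of weights $\geq m$, then
\begin{equation}\label{eq:weights}
H^q(T,\LL)\text{ has weights }\geq m+q.
\end{equation}
A local system on $\M_g$ and its monodromy representation are denoted by the same letter.

\subsection{Limit mixed Hodge structures}

Let $\sigma$ be a multicurve on $\Sigma_g$ with dual stable graph $\Gamma$. Write $E(\Gamma)$ for the set of edges and $b(\Gamma)$ for the first Betti number. The sum $g-b(\Gamma)$ of the vertex genera is the \emph{geometric genus}.

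The corresponding stratum of $\Mbar_g$ is $[\M_\Gamma/\Aut\,\Gamma]$, where $\M_\Gamma=\prod_v\M_{g_v,n_v}$. Let $T_\Gamma\to\M_\Gamma$ be the torus bundle obtained from the normal bundle by removing the coordinate hyperplanes. It is aspherical. Its fundamental group is the group $G_\Gamma\subset\Mod_g$ of mapping classes that preserve each curve of $\sigma$ with its orientation.

Let $\VV$ be a symplectic variation. Dehn twists act unipotently on it, and we write $N_\gamma$ for their logarithms. The limit mixed Hodge structures of $\VV$ form an admissible variation $\psi_\Gamma\VV$ on $T_\Gamma$, with monodromy $\VV|_{G_\Gamma}$. Denote its weight filtration by $M^\sigma$. We recall the following facts \cite{kashiwara,saito}.
\begin{enumerate}
\item The functor $\psi_\Gamma$ is exact and commutes with tensor products.
\item For $\gamma\in\sigma$ one has $N_\gamma M^\sigma_w\subset M^\sigma_{w-2}$.
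\item If $\sigma\subset\sigma'$, then $M^{\sigma'}$ is the monodromy filtration of $\sum_{\gamma\in\sigma'\setminus\sigma}N_\gamma$ relative to $M^\sigma$.
\end{enumerate}
The graded pieces of $\psi_\Gamma\HH$ in weights $0$, $1$, $2$ are $H^1(\Gamma)$, $\bigoplus_vH^1(C_v)$ and $H_1(\Gamma)(-1)$. Here the $C_v$ are the components of the normalized curve. Let $\EE_a$ denote the $a$th symmetric power of the standard variation on $\M_{1,1}$.

\begin{lem}\label{lem:limit}
Let $b=b(\Gamma)$, $k=\lambda_g$ and $\mu=(\lambda_1,\dots,\lambda_{g-1})$.
\begin{enumerate}
\item[(a)] The weights of $\psi_\Gamma\VV_\lambda$ are at least $\lambda_{b+1}+\dots+\lambda_g$, and $W_0\psi_\Gamma\VV_\lambda=S^\lambda H^1(\Gamma)$.
\item[(b)] If $b=g$, the graded pieces are constant and of Tate type.
\item[(c)] If $b=g-1$, the lowest weight piece is $S^\mu H^1(\Gamma)\otimes\EE_k$. Every graded piece is a sum of variations $\EE_a(-c)$ with $a+c\geq k$.
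\end{enumerate}
\end{lem}

\begin{proof}
Choose a symplectic basis $e_i,f_i$ adapted to the weight filtration, with $e_1,\dots,e_b$ spanning $H^1(\Gamma)$. A vector of torus weight $\nu$ in $\VV_\lambda$ then has weight $|\lambda|-\nu_1-\dots-\nu_b$. The minimum is attained at $\nu=\lambda$. The corresponding graded piece is the irreducible representation of $\mathrm{GL}_b\times\mathrm{Sp}_{2g-2b}$ of highest weight $\lambda$. This gives (a) and the first part of (c). Part (b) is clear from the case of $\HH$.

The lowest piece generates $\VV_\lambda$ under the nilradical of the opposite parabolic. If $b=g-1$, this nilradical is a sum of copies of $\EE_1$ and $\Q(-1)$. Since
\begin{equation}\label{eq:cg}
\EE_a(-c)\otimes\EE_1=\EE_{a+1}(-c)\oplus\EE_{a-1}(-c-1),
\end{equation}
tensoring with either of these never decreases $a+c$.
\end{proof}

\begin{lem}\label{lem:constant}
If $\sigma\subset\sigma'$ have dual graphs with the same first Betti number, then $M^\sigma=M^{\sigma'}$ on every symplectic variation.
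\end{lem}

\begin{proof}
Each curve of $\sigma'\setminus\sigma$ separates the piece of $\Sigma_g\setminus\sigma$ that contains it. Its twist therefore acts trivially on the graded pieces of $\psi_\Gamma\HH$, and hence on those of every $\psi_\Gamma\VV_\lambda$. The graded pieces of $\psi_\Gamma\VV$ are polarizable, hence semisimple, so the twist acts trivially on them too. By (3), the filtration does not change.
\end{proof}

\subsection{A spectral sequence}

Let $j:\M_g\to\Mbar_g$ be the inclusion. For a locally closed union of strata $i_S:S\to\Mbar_g$, put
$$H_S^\bullet(\VV)=H^\bullet(S,i_S^!j_!\VV).$$
For $S=\Mbar_g$ this is $H_c^\bullet(\M_g,\VV)$.

A \emph{coefficient system} $F$ is a contravariant functor on the category of stable graphs, with contractions and isomorphisms as morphisms. It defines a graph complex
$$C_S^p(F)=\bigoplus_{\Gamma}\big(F(\Gamma)\otimes\det E(\Gamma)\big)^{\Aut\,\Gamma}.$$
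The sum runs over the graphs with $p$ edges whose strata lie in $S$. The differential is the alternating sum of the maps $F(\Gamma/e)\to F(\Gamma)$. For example, restriction to subgroups makes $\Gamma\mapsto H^q(G_\Gamma,\VV)$ a coefficient system.

\begin{prop}\label{prop:ss}
There is a spectral sequence of mixed Hodge structures
$$E_1^{p,q}=C^p_S\big(\Gamma\mapsto H^q(G_\Gamma,\VV)\big)\implies H_S^{p+q}(\VV),$$
in which $H^q(G_\Gamma,\VV)=H^q(T_\Gamma,\psi_\Gamma\VV)$ and $d_1$ is the differential of the graph complex.
\end{prop}

\begin{proof}
Filter by supports in the closed loci of curves with at least $p$ nodes. The $E_1$-term is the sum, over the strata $\xi:\M_\Gamma\to\Mbar_g$, of the $\Aut\,\Gamma$-invariants in $H^\bullet(\M_\Gamma,\xi^!j_!\VV)$.

Near a stratum with $p$ nodes, $j$ is a product of $p$ inclusions of a punctured disk in a disk. In one variable, applying $i^!$ to the triangle $j_!\to Rj_\ast\to i_\ast i^\ast Rj_\ast$ gives $i^!j_!\cong i^\ast Rj_\ast[-1]$. Doing this in each variable gives
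$$\xi^!j_!\VV\cong\xi^\ast Rj_\ast\VV[-p]\otimes\det E(\Gamma).$$
The complex $\xi^\ast Rj_\ast\VV$ is the direct image of $\psi_\Gamma\VV$ along $T_\Gamma\to\M_\Gamma$. It computes the cohomology of a punctured neighborhood of the stratum.

Under the one-variable isomorphism, the connecting map into local cohomology is restriction to a punctured neighborhood of the new boundary divisor. This identifies $d_1$.
\end{proof}

\subsection{The handlebody locus}

Let $Z\subset\Mbar_g$ be the closed locus of curves of geometric genus zero, and let $U$ be its complement. There is a long exact sequence of mixed Hodge structures
\begin{equation}\label{eq:les}
\cdots\to H_Z^m(\VV)\to H_c^m(\M_g,\VV)\to H_U^m(\VV)\to H_Z^{m+1}(\VV)\to\cdots.
\end{equation}

Let $\HT$ be the locus in Teichm\"uller space where the short geodesics are meridians and cut the surface into planar pieces. A multicurve with planar complement determines a handlebody, and adding curves does not change this handlebody. Hence $\HM_g=[\HT/\HMod_g]$. In these terms, \cite[Theorem 1.4]{hp} says that $\HT$ is contractible; see also \cite{petersenwade}.

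Let $O_\varepsilon\subset\Mbar_g$ be the open set of curves that are cut into planar pieces by their nodes and short geodesics. Then $Z\subset O_\varepsilon$ and $O_\varepsilon\cap\M_g=\HM_g$.

\begin{prop}\label{prop:local}
The natural map $H_Z^\bullet(\VV)\to H_c^\bullet(O_\varepsilon,j_!\VV)=H_c^\bullet(\HM_g,\VV)$ is an isomorphism. The resulting mixed Hodge structure on $H_c^\bullet(\HM_g,\VV)$ is of Tate type.
\end{prop}

\begin{proof}
By Verdier duality, the map is dual to the restriction
$$H^\bullet(\HM_g,\VV^\vee)\to H^\bullet(Z,i_Z^\ast Rj_\ast\VV^\vee).$$
For $\delta<\delta'$ the closure of $O_\delta$ lies in $O_{\delta'}$, and $\bigcap_\delta O_\delta=Z$. By compactness the $O_\delta$ form a basis of neighborhoods of $Z$. The target is therefore the colimit of the groups $H^\bullet(O_\delta\cap\M_g,\VV^\vee)$. Every transition map is induced by an equivariant inclusion between two of the contractible spaces $\HT$, so it is an isomorphism.

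If $\Gamma$ has geometric genus zero, then $T_\Gamma$ is a torus bundle over a product of spaces $\M_{0,n}$, and its cohomology is of Tate type. The last claim now follows from Lemma \ref{lem:limit}(b) and Proposition \ref{prop:ss}.
\end{proof}

The map in Theorem \ref{thm:main} is thus the first map in \eqref{eq:les}, and it remains to study the weights of $H_U^\bullet(\VV)$.

\section{Weight zero}

\subsection{Tropicalizing a variation}

We give the edge dual to a short geodesic of length $\ell$ the length $\pi/\ell-\pi/\varepsilon$. The references \cite{cgp1,hp} use $\log(\varepsilon/\ell)$ instead. Linear interpolation between the two is a proper homotopy, so the choice does not affect the maps on cohomology. Marking the dual graph by means of the handlebody gives an equivariant map from $\HT$ to Outer space. Its quotient is $\tau$.

For $X\in\HT$, let $\sigma(X)$ be the multicurve of short geodesics. Points $X'$ near $X$ satisfy $\sigma(X')\supset\sigma(X)$, and all these multicurves have $b=g$. By Lemma \ref{lem:constant} and the connectedness of $\HT$, the filtration $M^{\sigma(X)}$ of $\VV$ does not depend on $X$. It is therefore invariant under $\HMod_g$. Define
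$$\VV^\trop=M_0^{\sigma(X)}\VV.$$

Every meridian $\gamma$ belongs to some $\sigma(X)$, and $N_\gamma M_0\subset M_{-2}=0$. So the action of $\HMod_g$ on $\VV^\trop$ factors through $\Out(F_g)$. The functor is exact because morphisms of mixed Hodge structures are strict. By Lemma \ref{lem:limit}(a), $\VV_\lambda^\trop=V_\lambda$.

\begin{prop}\label{prop:hm}
The map $H_c^\bullet(\CV_g,\VV^\trop)\to H_c^\bullet(\HM_g,\VV)$ is an isomorphism onto $W_0H_c^\bullet(\HM_g,\VV)$.
\end{prop}

\begin{proof}
In this proof we push all sheaves forward to coarse spaces, which does not change their cohomology. Let $\overline{\CV}_g$ be the space obtained by allowing edges of infinite length. The map $\tau$ extends to a proper map $\overline\tau:O_\varepsilon\to\overline{\CV}_g$ that sends nodes to infinite edges \cite[Proposition 4.1]{hp}.

For $\Gamma$ of geometric genus zero, let $Z'_\Gamma$ be the locus of metric graphs whose finite edges form a forest with quotient $\Gamma$. Its preimage under $\overline\tau$ is the stratum of $\Gamma$. The union $Z'$ of the $Z'_\Gamma$ is compact. Put $L=\VV^\trop$, and let $L_!$ be its extension by zero to $\overline{\CV}_g$. We obtain a commutative square
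\[\begin{tikzcd}
H^\bullet_{Z'}(\overline{\CV}_g,L_!)\arrow[r]\arrow[d]&H_Z^\bullet(\VV)\arrow[d,"\cong"]\\
H_c^\bullet(\CV_g,L)\arrow[r]&H_c^\bullet(\HM_g,\VV).
\end{tikzcd}\]

Filter the upper left corner by the number of infinite edges. Along $Z'_\Gamma$, the space $\overline{\CV}_g$ is modelled on
$$\Big(\prod_v\M^\trop_{0,n_v}\times(0,\infty]^{E(\Gamma)}\Big)\Big/\Aut\,\Gamma,$$
where the first factor is a product of cones of metric trees. So the graded piece indexed by $\Gamma$ is $(L\otimes\det E(\Gamma))^{\Aut\,\Gamma}$, placed in degree $|E(\Gamma)|$.

Filtering the lower left corner by the number of edges gives the same graded pieces. The left vertical map is filtered, and on graded pieces it is restriction to the cone point of the first factor. It is therefore an isomorphism.

The top map is filtered too. The length of each edge is a decreasing function of the length of the corresponding geodesic, and the latter is a radial coordinate transverse to a branch of the boundary. So on $E_1$-terms the top map is the inclusion $L\subset H^0(G_\Gamma,\VV)$ into the bottom row of Proposition \ref{prop:ss}.

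By \eqref{eq:weights}, the rows $q>0$ have positive weights, and by definition $W_0H^0(G_\Gamma,\VV)=L$. Hence the map is an isomorphism onto $W_0E_1$. It factors through the edge homomorphism $E_2^{p,0}\to H^p_Z(\VV)$, which is a morphism of mixed Hodge structures, so its image lies in $W_0$. The claim follows because $W_0$ is an exact functor.
\end{proof}

\subsection{Elliptic tails}

A \emph{tail} of a stable graph is an edge with a univalent endpoint of genus one. Contracting a tail does not change the geometric genus.

\begin{lem}\label{lem:tails}
Let $S$ be the locus of curves whose geometric genus lies in a given interval of positive integers. Suppose that the coefficient system $F$ takes every contraction of a tail to an isomorphism. Then $C_S^\bullet(F)$ is acyclic.
\end{lem}

\begin{proof}
An edge that is not a tail remains so when a further edge is inserted. We may therefore filter the complex by the number of edges that are not tails. On the associated graded, the differential only inserts tails.

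Contracting all tails of a graph gives a graph $\overline\Gamma$ without tails, since a bivalent vertex of genus zero is unstable. The associated graded is the sum of one subcomplex for each $\overline\Gamma$. On that subcomplex, $F$ is constant with value $F(\overline\Gamma)$.

If two tails meet at a vertex, the automorphism exchanging them acts trivially on $F$ and by $-1$ on $\det E$. Such graphs contribute zero. On the other hand, a single tail can be split off from any vertex of $\overline\Gamma$ of positive genus. Stability could fail only at a univalent vertex of genus one, and $\overline\Gamma$ has none. The subcomplex is thus
$$\Big(F(\overline\Gamma)\otimes\det E(\overline\Gamma)\otimes\bigotimes_{g_v>0}\big[\Q\xrightarrow{\ \sim\ }\Q\big]\Big)^{\Aut\,\overline\Gamma}.$$
This also holds for the graph of genus two with a single separating edge. Its extra automorphism acts trivially on both $F$ and $\det E$.

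The graph $\overline\Gamma$ has a vertex of positive genus, so the subcomplex is acyclic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
By Proposition \ref{prop:hm} and \eqref{eq:les}, we must show that $W_0H_U^\bullet(\VV)=0$. This property is preserved by extensions, so we may take $\VV=\VV_\lambda(-n)$.

If $n>0$, all weights in Proposition \ref{prop:ss} are positive. If $n=0$, then by \eqref{eq:weights} and Lemma \ref{lem:limit}(a), the weight zero part of $E_1$ is the single row $C_U^\bullet(\Gamma\mapsto S^\lambda H^1(\Gamma))$. Contracting a tail does not change $H^1(\Gamma)$. This row is therefore acyclic by Lemma \ref{lem:tails}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:odd}]
We have $V_{(k^g)}=(\det V)^{\otimes k}$, and $\det V$ has order two. So $H_c^\bullet(\CV_g,V_{(k^g)})$ is computed by graphs oriented by $\det E(\Gamma)$ if $k$ is even, and by $\det E(\Gamma)\otimes\det H^1(\Gamma)$ if $k$ is odd. These are the even and the odd orientation conventions \cite{conantvogtmann}.
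\end{proof}

\section{Curves of geometric genus one}

In this section $\VV=\VV_\lambda$ and $k=\lambda_g\geq1$. Let $Y$ be the locus of curves of geometric genus exactly one. It is closed in $U$.

On the strata in $U\setminus Y$, the limit of $\VV$ has weights at least $\lambda_{g-1}+\lambda_g\geq2k$, by Lemma \ref{lem:limit}(a). Proposition \ref{prop:ss} and \eqref{eq:weights} therefore give
\begin{equation}\label{eq:YU}
W_{2k-1}H_Y^\bullet(\VV)\cong W_{2k-1}H_U^\bullet(\VV).
\end{equation}

\subsection{The Tate classes}

Recall the Eichler--Shimura theorem in Hodge-theoretic form \cite{zucker}. The only cohomology of $\EE_0$ on $\M_{1,1}$ is $H^0=\Q$. For odd $a$, the variation $\EE_a$ has no cohomology. For even $a>0$, its only cohomology is $H^1$, which is an extension of $\Q(-a-1)$ by $\cusp_{a+2}$. We write $H^1_!$ for the cuspidal part.

Let $\Gamma$ be a graph of geometric genus one. Let $D(\Gamma)$ be the space of linear combinations of the half-edges at its genus one vertex whose coefficients sum to zero. This is a coefficient system on such graphs: when half-edges move to a new vertex of genus zero, their coefficients are added and assigned to the new edge.

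\begin{lem}\label{lem:elliptic}
Let $\LL$ be a variation on $T_\Gamma$ that is a sum of variations $\EE_a(-c)$ with $a+c\geq k$, all of the same weight $m$.
\begin{enumerate}
\item[(a)] For $w<2k$, the Hodge structure $\Gr^W_wH^\bullet(T_\Gamma,\LL)$ is a direct summand of a sum of Tate twists of the $\cusp_a$. In particular it vanishes for even $w$.
\item[(b)] In weights $w\leq\min(m+2,2k-1)$ there are only two contributions. They are $H^1_!(\M_{1,1},\LL)$, in degree one and weight $m+1$, and $D(\Gamma)\otimes H^1_!(\M_{1,1},\EE_1\otimes\LL)$, in degree two and weight $m+2$.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacobian of the genus one component defines a fibration $f:T_\Gamma\to\M_{1,1}$. Let $n$ be the valence of the genus one vertex. The fiber over an elliptic curve $E$ is a torus bundle over the product of some spaces $\M_{0,n_v}$ with the complement of the diagonals in $E^n/E$.

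Hence $R^if_\ast\Q$ has weights at least $i$, and its graded pieces are summands of sums of variations $\EE_1^{\otimes r}(-s)$ with $r,s\geq0$. The fiber is birational to the product of $E^n/E$ with an affine space, so
$$W_1R^1f_\ast\Q=D(\Gamma)\otimes\EE_1.$$

The Leray spectral sequence of $f$ has two columns, so it degenerates. By \eqref{eq:cg}, every constituent $\EE_a(-c)$ of $R^if_\ast\Q\otimes\LL$ again satisfies $a+c\geq k$. Its $H^0$ is nonzero only if $a=0$, and then has weight $2c\geq2k$. The non-cuspidal part of its $H^1$ has weight $2(a+c)+2>2k$. Only $\cusp_{a+2}(-c)$ remains in weights below $2k$. This proves (a), since pure polarizable Hodge structures are semisimple.

A constituent of $R^if_\ast\Q$ of weight $r$ contributes cuspidal classes of weight $m+r+1$. The constituents with $r\leq1$ are $R^0f_\ast\Q=\Q$ and $W_1R^1f_\ast\Q$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
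The mixed Hodge structure was constructed in Proposition \ref{prop:local}. The vanishing of $W_0H_U^\bullet(\VV)$ was shown in the proof of Theorem \ref{thm:zero}, which settles $w=0$.

By Lemma \ref{lem:limit}(c), we may apply Lemma \ref{lem:elliptic}(a) to every graded piece of $\psi_\Gamma\VV$, for every stratum in $Y$. Proposition \ref{prop:ss} and \eqref{eq:YU} then show that $\Gr^W_wH_U^\bullet(\VV)$ is a summand of a sum of Tate twists of the $\cusp_a$ whenever $w<2k$. For even $w$ it vanishes, and we conclude by \eqref{eq:les}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:period}]
The representation $\VV_{(2^g)}^\trop=(\det V)^{\otimes2}$ is trivial. A generator defines a class
$$s\in H^0(Z,i_Z^\ast Rj_\ast\VV_{(2^g)})$$
of Hodge type $(0,0)$. Cup product with $s$, followed by the Cartan projection, is a morphism of mixed Hodge structures $H_Z^\bullet(\VV_\lambda)\to H_Z^\bullet(\VV_{\lambda+(2^g)})$. On the $E_1$-terms of Proposition \ref{prop:ss} it is induced by the Cartan products
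$$s:\psi_\Gamma\VV_\lambda\to\psi_\Gamma\VV_{\lambda+(2^g)}.$$
These are injective, because under Borel--Weil the Cartan product is multiplication of sections of line bundles on an irreducible variety.

The representation $\VV_\lambda$ is a quotient of the generalized Verma module for the Siegel parabolic. The part of weight $2i$ of that module is $S^\lambda V\otimes\mathrm{Sym}^i(\mathrm{Sym}^2V^\vee)$. The kernel of the quotient map is generated by a vector with $i=k+1$ \cite{lepowsky}.

The dimension of $S^\lambda V$ does not change when $(2^g)$ is added to $\lambda$. So $s$ is bijective on $W_{2k+1}$, and its cokernel has weights at least $2k+2$. By \eqref{eq:weights}, the map on $H_Z^\bullet$ is an isomorphism on $W_{2k+1}$. Now apply Theorem \ref{thm:main} to both sides.
\end{proof}

\subsection{The first cusp forms}\label{subsec:first}

Define
$$B^\bullet=H^\bullet\Big(C_Y\big(\Gamma\mapsto D(\Gamma)\otimes S^\mu H^1(\Gamma)\big)\Big).$$

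\begin{proof}[Proof of Theorem \ref{thm:cusp}]
The groups $H_Z^\bullet(\VV)$ have only even weights. So \eqref{eq:les} and \eqref{eq:YU} identify $\Gr^W_wH_c^\bullet(\M_g,\VV)$ with $\Gr^W_wH_Y^\bullet(\VV)$ for odd $w<2k$. The first assertion was shown in the proof of Theorem \ref{thm:main}. It implies the vanishing assertion for $k\leq2$, since there are no cusp forms of weight below $12$.

Assume from now on that $k\geq3$, so that $k+2<2k$. We claim that
\begin{equation}\label{eq:claim}
W_{k+2}H_Y^j(\VV)\cong\big(\cusp_{k+3}\oplus\cusp_{k+1}(-1)\big)\otimes B^{j-2}.
\end{equation}
The right side is pure of weight $k+2$, so this gives both the vanishing and the formula.

We first separate off the lowest weight piece of the coefficients. Over $Y$, the groups $H^1(C)$ of the nodal curves form a local subsystem of $i_Y^\ast j_\ast\HH$. The kernel of its map to $\EE_1$ has fibers $H^1(\Gamma)$. Consider the tensor products, in all orders, of $k$ copies of $H^1(C)$ and $|\lambda|-k$ copies of $H^1(\Gamma)$. Let $\Ab\subset i_Y^\ast j_\ast\VV$ be the image of their sum under the projection $\HH^{\otimes|\lambda|}\to\VV$.

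This image has weights at most $k$ and contains the highest weight vector. On each stratum it is therefore the lowest weight piece $S^\mu H^1(\Gamma)\otimes\EE_k$. The construction takes place in the heart of the constructible $t$-structure on mixed Hodge modules \cite[4.6]{saito}. So multiplication gives a morphism
$$i_Y^!j_!\Q\otimes\Ab\longrightarrow i_Y^!j_!\VV$$
in the derived category of mixed Hodge modules. The proof of Proposition \ref{prop:ss} applies to its source and to its cone. The resulting coefficient systems are $H^q(G_\Gamma,\Ab)$ and $H^q(G_\Gamma,\VV/\Ab)$, respectively.

For the cone, the limit of $\VV/\Ab$ has weights at least $k+1$. By Lemma \ref{lem:elliptic}(b), $W_{k+2}E_1$ is concentrated in the row $q=1$, with coefficient system
$$\Gamma\mapsto H^1_!(\M_{1,1},\Gr^W_{k+1}\psi_\Gamma\VV).$$
This depends only on $H^1(\Gamma)$, and contracting a tail induces an isomorphism on it. By Lemma \ref{lem:tails}, the cone has no cohomology in weights at most $k+2$.

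For the source, Lemma \ref{lem:elliptic}(b) gives two rows in $W_{k+2}E_1$. The row $q=1$ has coefficients $H^1_!(\M_{1,1},\EE_k)\otimes S^\mu H^1(\Gamma)$, and it is acyclic by Lemma \ref{lem:tails}. The row $q=2$ has coefficients
$$H^1_!(\M_{1,1},\EE_1\otimes\EE_k)\otimes D(\Gamma)\otimes S^\mu H^1(\Gamma).$$
By \eqref{eq:cg}, the first factor is $\cusp_{k+3}\oplus\cusp_{k+1}(-1)$. The restriction maps on $D(\Gamma)\otimes\EE_1=H^1(E^n/E)$ are pullbacks to diagonals, and these add the coefficients of the colliding half-edges. So this row is the complex defining $B^\bullet$, tensored with the first factor. This proves \eqref{eq:claim}.

It remains to construct the long exact sequence, for $g\geq3$. Graphs whose genus one vertex is univalent have $D(\Gamma)=0$. Every other graph arises from a graph $\Gamma_0$ of $\CV_{g-1}$ by marking either a vertex or the midpoint of an edge.

Filter the complex by the number of edges of $\Gamma_0$. For a vertex $v$ of $\Gamma_0$, let $D_v$ be the space of linear combinations of its half-edges with coefficient sum zero. The piece of the associated graded over $\Gamma_0$ is obtained from
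$$\bigoplus_vD_v\longrightarrow\Q^{E(\Gamma_0)}$$
by tensoring with $S^\mu H^1(\Gamma_0)\otimes\det E(\Gamma_0)$ and taking invariants. The displayed map assigns to an edge the sum of the coefficients of its two halves.

Its kernel is the space of flows, which is $H_1(\Gamma_0)$. Its cokernel is identified with $\Q$ by summing over the edges, because $\Gamma_0$ is connected. We obtain a spectral sequence with two rows, whose $d_1$ is the usual edge differential. The rows compute $H_c^\bullet(\CV_{g-1},V^\vee\otimes V_\mu)$ and $H_c^\bullet(\CV_{g-1},V_\mu)$, and this gives the sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The space $\CV_{g-1}$ has dimension $3g-6$. So the long exact sequence gives
$$B^{3g-5}\cong H_c^{3g-6}(\CV_{g-1},\det V)=\mathcal J_{g-1}.$$
The $\mathfrak{sl}_2$ weight system is nonzero on the theta graph with any number of bubbles inserted in an edge, so $\mathcal J_{g-1}\neq0$. For odd $k\geq9$, at least one of $\cusp_{k+1}$ and $\cusp_{k+3}$ is nonzero.
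\end{proof}

\section{The Leray--Serre spectral sequences}

We now prove Theorem \ref{thm:leray}. For a compact space $X$, let $\Delta\subset X^n$ be the union of the diagonals, and put
$$K^\bullet(X)=H^\bullet(X^n,\Delta).$$
This is the compactly supported cohomology of the configuration space of $X$. It is a homotopy functor for arbitrary continuous maps.

For a proper family $\mathcal X\to S$, let $K(\mathcal X)$ be the corresponding complex of sheaves on $S$. It is the derived direct image from the $n$th fiber power of the constant sheaf on the complement of $\Delta$, extended by zero. If $\mathcal C\to\M_g$ is the universal curve, then $K(\mathcal C)=R\pi_!\Q$.

Let $\mathcal G\to\CV_g$ be the universal graph. Contracting the trees that carry only legs gives a map from $\CV_{g,n}$ to the $n$th fiber power of $\mathcal G$. This map is an isomorphism over the complement $\mathcal F$ of $\Delta$. Over a point of $\Delta$, its fiber has a factor $[0,\infty)$, namely the length of the stem of a tree. Such a fiber has no compactly supported cohomology. Hence
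$$K(\mathcal G)\cong R\rho_!\Q\qquad\text{and}\qquad H_c^\bullet(\mathcal F)\cong H_c^\bullet(\CV_{g,n}).$$
Contracting a forest is a homotopy equivalence, so $R^q\rho_!\Q$ is the local system $K^q(\Gamma)$. This description is due to \cite{bcgy}.

The collar of a short geodesic of length $\ell$ is conformally a flat cylinder of modulus at least $\pi/\ell-1$. Project its middle part, of modulus $\pi/\ell-\pi/\varepsilon$, onto the corresponding edge, and send the rest of the surface to the vertices. This defines a map $c:\mathcal C|_{\HM_g}\to\mathcal G$ over $\tau$, and hence a morphism of complexes
\begin{equation}\label{eq:c}
c^\ast:\tau^\ast R\rho_!\Q\longrightarrow R\pi_!\Q|_{\HM_g}.
\end{equation}
On each fiber, $c$ is homotopic to the inclusion of $\Sigma_g$ in the handlebody followed by a retraction onto a spine. So on cohomology sheaves \eqref{eq:c} is the map considered in \cite[\S5]{hp}.

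\begin{lem}\label{lem:fiber}
The variation $R^q\pi_!\Q$ is symplectic, and $c^\ast$ identifies $R^q\rho_!\Q$ with $(R^q\pi_!\Q)^\trop$.
\end{lem}

\begin{proof}
The closed cover of $\Delta$ by the diagonals gives a Mayer--Vietoris spectral sequence converging to $K^\bullet(X)$. It is natural in $X$, and its $E_1$-terms are sums of groups $H^\bullet(X^m)$. For the universal curve it is a spectral sequence of admissible variations, and its $E_1$-terms are symplectic. This proves the first claim.

Since $H^\bullet(\Sigma_g)^\trop=H^\bullet(\Gamma)$, the map $c^\ast$ is an isomorphism onto $E_1^\trop$. The functor $(-)^\trop$ is exact. It therefore suffices to show that the image of $K^q(\Gamma)\to K^q(\Sigma_g)$ lies in $W_0$ of the limit mixed Hodge structure.

Let $C_0\in Z$ be a curve with dual graph $\Gamma$. Up to homotopy, $c$ factors as $\Sigma_g\to C_0\to\Gamma$. The specialization map $K^q(C_0)\to K^q(\Sigma_g)$ is a morphism of mixed Hodge structures.

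Let $X_\bullet$ be the simplicial variety given by the homotopy pushout of the nodes and the normalization of $C_0$ along the set of branches. Then $X_\bullet\to C_0$ is a homotopy equivalence on realizations, and the simplicial finite set $\pi_0X_\bullet$ realizes to $\Gamma$. Apply $X\mapsto(X^n,\Delta)$ levelwise to $X_\bullet\to\pi_0X_\bullet$. By \cite{deligne}, this exhibits $K^q(\Gamma)\to K^q(C_0)$ as a morphism of mixed Hodge structures whose source has weight zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leray}]
Proper pullback, the morphism \eqref{eq:c} and extension by zero give a map
$$R\Gamma_c(\CV_g,R\rho_!\Q)\longrightarrow R\Gamma_c(\M_g,R\pi_!\Q)$$
compatible with the canonical truncations. It induces a map of Leray--Serre spectral sequences, and the target is a spectral sequence of mixed Hodge structures. By Lemma \ref{lem:fiber} and Theorem \ref{thm:zero}, the map is an isomorphism onto $W_0E_2$. It is then an isomorphism onto $W_0E_r$ for all $r\geq2$.

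It remains to identify the map on abutments with the isomorphism of Chan--Galatius--Payne. The latter is induced by the tropicalization map of $\M_{g,n}$ \cite[Proposition 4.3]{hp}.

Let $P$ be the coarse space of tropical curves of genus $g$, with vertex genera allowed, carrying $n$ points that need not be distinct. It is the cone over a finite complex, and the coarse space of $\mathcal F$ is the complement of a closed subcone. We have two maps $\alpha,\beta:\M_{g,n}\to P$.
\begin{itemize}
\item The map $\alpha$ tropicalizes the unpointed surface $X$, and applies the collapse map $c$ to the marked points. The definition of $c$ makes sense for every $X\in\M_g$.
\item The map $\beta$ tropicalizes the punctured surface $X^\circ$, and then contracts the trees that carry only legs.
\end{itemize}
Both induce pointed maps $\M_{g,n}^+\to\mathcal F^+$ between the one-point compactifications of the coarse spaces. On $H_c^\bullet(\mathcal F)$, the map $\alpha$ induces our map of abutments, and $\beta$ induces that of Chan--Galatius--Payne. We show that these two pointed maps are homotopic.

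First, $\alpha$ and $\beta$ are at bounded distance from each other. For a geodesic of length $\ell$, the largest modulus of an annulus homotopic to it lies between $\pi/\ell-1$ and $\pi/\ell$. Cut the collars of $X$ along the flat circles through the marked points. The resulting cylinders are pairwise non-homotopic annuli in $X^\circ$.

Conversely, take an annulus in $X^\circ$ of large modulus $m$ that is essential in $X$. It contains a flat subcylinder of a collar of modulus $m-O(1)$, as one sees by applying \cite[Theorem 2.1]{mcmullen} in the annular cover. This subcylinder contains no marked point. So the long edges of $\alpha$ and $\beta$ correspond, and their lengths differ by $O(1)$. The remaining edges have bounded length, and contracting them gives the same marked graph on both sides. This proves the bound.

Now multiply all edge lengths by $t\in(0,1]$. This deforms $\alpha$ and $\beta$ through pointed maps. For small $t$, the two maps into the compact polyhedron $\mathcal F^+$ are uniformly close, and they are therefore homotopic.
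\end{proof}

\end{document}
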